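\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\Ac}{\mathcal A}\newcommand{\Bc}{\mathcal B}
\newcommand{\Ec}{\mathcal E}\newcommand{\Kc}{\mathcal K}
\newcommand{\Mc}{\mathcal M}\newcommand{\Nc}{\mathcal N}
\newcommand{\Oc}{\mathcal O}\newcommand{\Pc}{\mathcal P}
\newcommand{\Tc}{\mathcal T}\newcommand{\Zc}{\mathcal Z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Talbot Carpets, Number Fields, and Large Power Loss\\ in the Mizohata--Takeuchi Conjecture}
\author{Claude}
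\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in high dimensions the local Mizohata--Takeuchi conjecture fails by a factor $R^{1/2-\epsilon}$ on the sphere, and on every $C^4$ hypersurface with a point of nonzero Gaussian curvature. The previous exponents either tend to zero with the smoothness or are small unspecified constants. For the paraboloid, with the X-ray transform taken in normal directions, we obtain a loss of $R^{1-\epsilon}$. This exponent is asymptotically optimal as the dimension grows. The construction amplifies a parity obstruction in the Talbot effect, using number fields of bounded root discriminant.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a compact $C^2$ hypersurface $\Sigma\subseteq\R^n$, a function $f\in L^2(\Sigma)$, a weight $w\ge0$ and a line $\ell$, set
\[
\Ec_\Sigma f(x)=\int_\Sigma e^{2\pi i x\cdot\xi}f(\xi)\,d\sigma(\xi),\qquad Xw(\ell)=\int_\ell w .
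\]
Let $C_\Sigma(R)$ be the best constant in the inequality
\[
\int|\Ec_\Sigma f|^2w\le C_\Sigma(R)\,\sup_\ell Xw(\ell)\,\norm f_{L^2(\Sigma)}^2
\]
for weights supported in the ball $B_R$. Let $C^\perp_\Sigma(R)\ge C_\Sigma(R)$ be the best constant when $\ell$ runs only over lines parallel to a normal of $\Sigma$. These are the lines along which wave packets travel.

\begin{conj}[Local Mizohata--Takeuchi]
For every $\epsilon>0$, $C_\Sigma(R)\lesssim_{\Sigma,\epsilon}R^\epsilon$.
\end{conj}

For strictly convex $\Sigma$ with nonvanishing curvature, Carbery--Iliopoulou--Wang \cite[Theorem 1.2]{CIW} improved the trivial bound $O(R)$ to
\begin{equation}\label{eq:CIW}
C_\Sigma(R)\le C_\Sigma^\perp(R)\lesssim_{\Sigma,\epsilon}R^{\frac{n-1}{n+1}+\epsilon}.
\end{equation}
In the other direction, Cairo \cite{Cai} found a logarithmic loss. Cairo--Zhang \cite{CZ} then obtained the loss $R^{\frac{n-1}{n-1+k}-\epsilon}$ after a small $C^k$ perturbation of $\Sigma$. Gottlieb Fenves \cite{Fen} replaced $R^{-\epsilon}$ by $\exp(-O(\sqrt{\log R\log\log R}))$ and showed that this exponent is attained generically in $C^k$. It tends to zero as $k\to\infty$. Most recently, Cairo, Gottlieb Fenves, Kova\v c, Oliveira, Zakharov and Zhang \cite{CFKOZZ} proved $C_\Sigma(R)\gtrsim R^{\alpha_\beta}$ for every $C^{2,\beta}$ hypersurface that is curved somewhere. Their exponent $\alpha_\beta>0$ is very small and does not depend on $n$.

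We prove that in high dimensions the loss is a large power, however smooth $\Sigma$ is, and with no perturbation. For $0<\epsilon<1/2$ put $n_\epsilon=\exp\exp(C_0\epsilon^{-3})$, where $C_0$ is a sufficiently large absolute constant.

\begin{thm}\label{thm:main}
Let $\Sigma\subseteq\R^n$ be a compact $C^4$ hypersurface whose second fundamental form has rank at least $n_\epsilon$ at some point. Then for all large $R$,
\[
C_\Sigma(R)\gtrsim_{\Sigma,\epsilon}R^{\frac12-\epsilon}.
\]
\end{thm}

When $n-1\ge n_\epsilon$, the hypothesis holds for the sphere, for the paraboloid, and for an open dense set of $C^k$ hypersurfaces, $4\le k\le\infty$. By comparison, the exponent of \cite{CZ,Fen} is at most $1/3$ once $k\ge2(n-1)$.

For the paraboloid $\mathbb P^{n-1}=\{(\xi,|\xi|^2):|\xi|\le1\}$ and normal directions, almost nothing can be gained over the trivial bound.

\begin{thm}\label{thm:normal}
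If $n-1\ge n_\epsilon$, then $C^\perp_{\mathbb P^{n-1}}(R)\gtrsim_{n,\epsilon}R^{1-\epsilon}$ for all large $R$.
\end{thm}

By \eqref{eq:CIW}, the growth exponent of $C^\perp_{\mathbb P^{n-1}}$ therefore lies between $1-O((\log\log n)^{-1/3})$ and $1-\frac2{n+1}$. In particular it tends to $1$.

Both theorems come from a free Schr\"odinger wave that keeps much of its mass on a set which every straight trajectory visits only briefly. Write $e(s)=e^{2\pi is}$. For a symmetric matrix $G$ write $G(\xi)=\xi\cdot G\xi$ and
\[
U^G_tf(x)=\int\hat f(\xi)\,e(x\cdot\xi+tG(\xi))\,d\xi .
\]

\begin{thm}\label{thm:model}
For each $0<\epsilon<1/2$ there is $m\le\exp\exp(O(\epsilon^{-3}))$ with the following property. For all large $S$ there are a unit vector $f\in L^2(\R^m)$ with $\hat f$ supported in $B_1$, and a Borel set $E\subseteq\R^m_x\times\R_t$ contained in $B_{O_\epsilon(S)}$, such that
\[
\int_E|U^{\mathrm{Id}}_tf(x)|^2\,dx\,dt\gtrsim_\epsilon S^{1-\epsilon},
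\]
while every line $\ell$ satisfies
\[
\int_{\ell\cap E}|dt|\lesssim_\epsilon S^\epsilon,\qquad\int_{\ell\cap E}|dx|\lesssim_\epsilon S^{\frac12+\epsilon}.
\]
\end{thm}

\subsection{Additional directions}

The main remaining question is whether \eqref{eq:CIW} is sharp for the sphere in each fixed dimension. We neither prove nor disprove this. Our theorems say nothing in low dimensions. For $k\le n-1$, the perturbed surfaces of \cite{CZ,Fen} still have a larger exponent than Theorem~\ref{thm:main} provides. The number $1/2$ arises because we can break up the lines in $\{t=\mathrm{const}\}$ only down to the width of a wave packet. We do not know whether the exponent of the sphere tends to $1$.

\subsection{Some notation}

We write $A\lesssim B$ or $A=O(B)$ for $A\le CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$. The construction depends on a large integer $q$, and the scale $S$ is large in terms of $q$. In Section~\ref{sec:talbot} and in all bounds for dimensions and exponents, implicit constants are absolute. Elsewhere they may depend on $q$ and $\Sigma$, but never on $S$. Balls $B_r$ are centered at the origin, and $\norm x_\T$ is the distance from $x\in\R$ to $\Z$. We fix a smooth $\chi\ge0$ supported in $[-1,1]$ with $\int\chi^2=1$.

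\section{Reductions and a sketch}

\subsection{Passing to a general hypersurface}

As in \cite{CFKOZZ}, we rescale a small cap. To make the cap as large as possible we first remove the cubic Taylor term, using a quantitative form of Birch's theorem.

\begin{thm}[{\cite[Theorem 4]{DK}}]\label{thm:birch}
A real cubic form in at least $m+\binom{m+2}3$ variables vanishes on some $m$-dimensional subspace.
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:normal}, assuming Theorem \ref{thm:model}]
Take $m,f,E$ from Theorem~\ref{thm:model}. An invertible affine map of $\Sigma$ changes $C_\Sigma(R)$ and $R$ only by bounded factors. So we may assume that $\Sigma$ contains the graph near $0$ of $\psi=\psi_2+\psi_3+O(|\cdot|^4)$, where $\psi_j$ is a form of degree $j$ and $\psi_2$ is positive definite on a subspace of dimension at least $n_\epsilon/2$. Theorem~\ref{thm:birch} gives an $m$-dimensional subspace of it on which $\psi_3=0$. Take suitable coordinates $\xi$ on this subspace and $\eta$ on its $\psi_2$-orthogonal complement. Since $|\xi|^2|\eta|\le|\eta|^2+|\xi|^4$,
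\[
\psi(\xi,\eta)=|\xi|^2+O(|\eta|^2+|\xi|^4).
\]
Put $r=S^{-1/2}$ and $\psi_r=r^{-2}\psi(r\,\cdot)$. The function $\varrho=\psi_r-|\xi|^2$ is $O(1/S)$ on the set $\Delta=\{|\xi|\le1,\ |\eta|\le S^{-1/2}\}$.

Let $\Ec_r$ and $\Ec_0$ be the operators on $L^2(\Delta)$ with kernels $e(x\cdot\xi+y\cdot\eta+t\psi_r)$ and $e(x\cdot\xi+y\cdot\eta+t|\xi|^2)$. Set
\[
g(\xi,\eta)=\hat f(\xi)\ind_\Delta(\xi,\eta),\qquad E'=\{(x,y,t):(x,t)\in E,\ |y|\le S^{1/2}/10\}.
\]
Then $\norm{\Ec_0g}^2_{L^2(E')}\gtrsim S^{1-\epsilon}\norm g_2^2$. Moreover
\[
\Ec_0g=\sum_{j\ge0}\frac{(-2\pi it)^j}{j!}\,\Ec_r(\varrho^jg),
\]
and $|t|\lesssim S$ on $E'$. Hence $\norm{\Ec_r}^2_{L^2(\Delta)\to L^2(E')}\gtrsim S^{1-\epsilon}$.

Let $w(x,y,t)=\ind_{E'}(rx,ry,r^2t)$, which is supported in $B_R$ with $R\asymp Sr^{-2}$. Undoing the scaling gives
\[
\norm{\Ec_\Sigma}^2_{L^2(\Sigma)\to L^2(w)}\gtrsim r^{-2}S^{1-\epsilon},\qquad
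Xw\lesssim r^{-2}S^\epsilon+r^{-1}S^{\frac12+\epsilon}\lesssim r^{-2}S^\epsilon .
\]
Thus $C_\Sigma(R)\gtrsim S^{1-2\epsilon}\asymp R^{1/2-\epsilon}$.

For the paraboloid, $\varrho=|\eta|^2$ for every $r$, so we may take $r=1/2$ and $R\asymp S$. On a normal line, arc length is comparable to $|dt|$, so $Xw\lesssim S^\epsilon$ there. This gives $C^\perp_{\mathbb P^{n-1}}(R)\gtrsim R^{1-2\epsilon}$, and we replace $\epsilon$ by $\epsilon/2$.
\end{proof}

\begin{rmk}
If $\Sigma$ is only $C^{2,\beta}$, $0<\beta\le1$, omit Theorem~\ref{thm:birch} and take $r=S^{-1/\beta}$. The same proof gives the exponent $\frac\beta{2+\beta}-\epsilon$.
\end{rmk}

\subsection{A reduction to short time intervals}

It suffices to control lines during time intervals of length $S^{1/2}$. The \emph{speed} of the line $\{(x_0+tv,t)\}$ is $|v|$. A line on which $t$ is constant is \emph{horizontal}.

\begin{prop}\label{prop:window}
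For each large $q$ there are $m\le\exp\exp(O(q))$ and a positive definite $m\times m$ matrix $G$ with the following property. For all large $S$ there are a unit vector $f\in L^2(\R^m)$ with $\hat f$ supported in $B_3$, and a Borel set $E\subseteq B_{O(S)}\times[-2S,2S]$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\int_E|U^G_tf|^2\gtrsim S^{1-1/q}$.
\item For every line $\ell$ and every interval $I$ of length $S^{1/2}$, the $x$-projection of $\ell\cap E\cap(\R^m\times I)$ is covered by $O(S^{2/q})$ balls of radius $S^{1/2}$.
\item If $\ell$ is not horizontal and has speed $V$, the $t$-projection of this set is covered by $O((1+V)S^{3/q})$ intervals of length $1/(1+V)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:model}, assuming Proposition \ref{prop:window}]
Let $q=b^2$ for a large integer $b$, and put
\[
S_i=S^{i/b},\qquad W_i=S^{1-i/(2b)},\qquad T_i=S/S_i=W_{2i}.
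\]
For $1\le i\le b$, apply the proposition at scale $S_i$ and dilate by $(x,t)\mapsto(T_i^{1/2}x,T_it)$. Then translate in time by independent uniform elements of $[-3S,3S]$. We obtain $L^2$-normalized solutions $u_i(x_i,t)$ and sets $E_i$. The intervals $I$ now have length $W_i$, and the balls in (ii) have radius $S^{1/2}$. Let
\[
u=\prod_{i=1}^b u_i(x_i,t),\qquad E=\{(x_1,\dots,x_b,t):|t|\le S,\ (x_i,t)\in E_i\text{ for all }i\}.
\]
For each $|t|\le S$, part (i) shows that the expected mass of $u_i(\cdot,t)$ on the $t$-slice of $E_i$ is $\gtrsim S^{-1/q}$. By independence, some choice of translations gives $\int_E|u|^2\gtrsim S^{1-1/b}$.

For a horizontal line, the required bounds are immediate from (ii). For any other line $\ell$, let $\Nc_i$ be the least number of intervals of length $W_i$ covering the $t$-projection of $\ell\cap E$. This is nondecreasing in $i$, and $\Nc_1\lesssim S^{1/(2b)}$. Let $V_i$ be the speed of the $(x_i,t)$-projection of $\ell$, measured before the dilation. For $i<b$ there are two cases.
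\begin{itemize}
\item If $V_i\ge S^{1/(2b)}$, the line crosses each ball from (ii) in time $O(W_{i+1})$. Hence $\Nc_{i+1}\lesssim S^{2/q}\Nc_i$.
\item If $V_i<S^{1/(2b)}$, then (iii) gives $\Nc_{2i}\lesssim S^{1/(2b)+3/q}\Nc_i$.
\end{itemize}
Starting from $i=1$, we reach an index $\ge b$ in at most $b$ steps, of which at most $1+\log_2b$ are of the second kind. So $\Nc_b\lesssim S^{O(\log b/b)}$. Now (iii) for $E_b$, and (ii) for all the $E_i$, give
\[
\int_{\ell\cap E}|dt|\lesssim\Nc_bS^{3/q},\qquad\int_{\ell\cap E}|dx|\lesssim\Nc_bS^{1/2+2/q}.
\]
Take $b$ to be a large constant times $\epsilon^{-3/2}$. A linear change of variables independent of $S$ turns $G\oplus\dots\oplus G$ into the identity and puts the frequencies in $B_1$.
\end{proof}

\subsection{A sketch of the proof of Proposition \ref{prop:window}}

The periodic solution $\sum_{a\in\Z}e(ax+\theta a^2)$ is supported on $\Z$ at $\theta=0$, on $\frac12\Z$ at $\theta=\frac14$, and on $\frac12+\Z$ at $\theta=\frac12$. This is the Talbot effect \cite{BK}. A line through the first and last of these sets lies in $\frac14+\frac12\Z$ at the middle time, so it misses the second. In Section~\ref{sec:talbot} we extend this obstruction to longer linear relations among the times. We then run many such solutions at different rates, in different coordinates.

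Section~\ref{sec:fields} places a copy of this model at all but one of the real embeddings of a number field of degree $\asymp\log S$. By pigeonholing, any $4S^{1/q}$ of the relevant times satisfy a short linear relation. A single embedding at which the relation is obstructed then prevents a line from meeting the set at all those times. The resulting set still contains many points of horizontal lines. Section~\ref{sec:envelopes} breaks these up by confining the wave to thin spherical shells at many scales.

\begin{rmk}
Number fields were brought to this problem in \cite{CFKOZZ}, following the disproofs of the unit distance and sum-product conjectures (see \cite{BSSZ} and the references in \cite{CFKOZZ}). There each embedding contributes a constant gain at a much larger constant cost. Periodic solutions were used for counterexamples in \cite{BKNO}, and \cite{BGNO} relates the conjecture to Wigner distributions. Our parity obstruction is in the spirit of the contextuality arguments of quantum mechanics \cite{Mer,BCE}. Section~\ref{sec:envelopes} uses Meyer's cut-and-project sets \cite{Mey}, and uses spheres to avoid lines as Behrend did \cite{Beh}.
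\end{rmk}

\section{Talbot carpets and linear relations}\label{sec:talbot}

Set $H_{2q}=25^{2q}$ and $H_{j-1}=H_j^{25}$ for $4\le j\le2q$, and let
\[
\Omega=2(3H_3^{22})^{2q},\qquad\Lambda=2^{\Omega^3},\qquad\rho=\Omega^{-2},\qquad\delta=\Omega^{-25}.
\]
Then $\log\Omega\le H_{2q}^2$, so $\Omega\le\exp\exp(O(q))$.

\subsection{The parity obstruction}

For $H\in\{H_3,\dots,H_{2q}\}$ define
\[
\Theta_H(x,\theta)=c_H\sum_{a\in\Z}e^{-\pi a^2/H^{10}}e(ax+\theta a^2),\qquad
Y_H(\theta)=\{x\in\R:|\Theta_H(x,\theta)|>e^{-H^4}\},
\]
where $0<c_H\le1$ is chosen so that $\int_0^1|\Theta_H|^2dx=1$.

\begin{lemma}\label{lem:talbot}
Let $\norm{\theta-\theta^*}_\T\le H^{-10}$ and $x\in Y_H(\theta)$.
\begin{enumerate}[label=(\roman*)]
\item If $\theta^*\in\{0,\frac12\}$, then $\norm{x-\theta^*}_\T\le H^{-5/2}$.
\item If $\theta^*=1/(2r)$ with $r$ even and $0<|r|\le H$, then $\norm{rx}_\T\le|r|H^{-5/2}$.
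\end{enumerate}
\end{lemma}

\begin{proof}
Let $|\eta|\le H^{-10}$ and $z=H^{-10}-2i\eta$, so that $\operatorname{Re}(1/z)\ge H^{10}/5$. By Poisson summation, $\Theta_H(x,\eta)=c_Hz^{-1/2}\sum_{j\in\Z}e^{-\pi(x-j)^2/z}$. Hence
\[
|\Theta_H(x,\eta)|\le O(H^5e^{-\pi H^5/5})\le H^{-1}e^{-H^4}\qquad\text{when }\norm x_\T\ge H^{-5/2}.
\]
This proves (i), because $e(a^2/2)=e(a/2)$. For even $r$, the function $a\mapsto e(a^2/(2r))$ has period $r$. Its finite Fourier expansion gives $|\Theta_H(x,\frac1{2r}+\eta)|\le\sum_{j\bmod r}|\Theta_H(x+j/r,\eta)|$, which proves (ii).
\end{proof}

\begin{lemma}\label{lem:rates}
There are pairs $(h_l,\vartheta_l)\in[0,1]^2$, $1\le l\le\Omega^6$, such that
\[
\Big|\Omega^{-6}\sum_le(h_ls+\vartheta_lc)\Big|\le\Omega^{-1}
\]
whenever $c\in\Z$, $s\in\R$, $|c|,|s|\le\Lambda^2$, and either $c\ne0$ or $|s|\ge\Omega$.
\end{lemma}

\begin{proof}
Choose the pairs independently and uniformly. For fixed $(c,s)$, the expectation has modulus at most $1/(\pi\Omega)$. By Hoeffding's inequality, a deviation of $1/(3\Omega)$ has probability at most $4e^{-\Omega^4/100}$. Take a union bound over $c$ and over a $\Lambda^{-1}$-net of values of $s$, which makes $e^{O(\Omega^3)}$ cases. The average is $2\pi$-Lipschitz in $s$, so this suffices.
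\end{proof}

Fix these pairs. Call an integer vector \emph{balanced} if its entries sum to zero. Call $r\in\Z^j$, where $3\le j\le2q$, \emph{admissible} if it is balanced and primitive, has no zero entry, has exactly two odd entries, and satisfies $|r|_\infty\le H_j$.

\begin{prop}\label{prop:parity}
Let $r\in\Z^j$ be admissible, let $H=H_j$, and let $s\in[-\Lambda,\Lambda]^j$ satisfy $r\cdot s=0$. Suppose $|c\cdot s|\ge\Omega$ for every balanced $c\in\Z^j\setminus\Z r$ with $|c|_\infty\le H^{22}$. Then there is an $l$ such that
\[
\sum_ir_ix_i\ne0\qquad\text{whenever }x_i\in Y_H(\vartheta_l+h_ls_i)\text{ for }1\le i\le j .
\]
\end{prop}

\begin{proof}
We may assume $r_1,r_2$ are odd. Put $\theta^*=(\frac12,0,\frac1{2r_3},0,\dots,0)$, so that $r\cdot\theta^*\in\Z$. Consider
\[
P(\theta)=\prod_{i=1}^j\cos^{2H^{22}}\big(\pi(\theta_i-\theta_i^*)\big)=\sum_{|c|_\infty\le H^{22}}p_c\,e(c\cdot(\theta-\theta^*)).
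\]
Here $p_c\ge0$, $\sum p_c=1$, and $p_0\ge(3H^{22})^{-2q}\ge2/\Omega$.

Average $P$ over the points $\theta^{(l)}=(\vartheta_l+h_ls_i)_i$. Each $c\in\Z r$ contributes $p_c$. By Lemma~\ref{lem:rates}, the other terms together contribute at most $1/\Omega$ in modulus. So for some $l$ we have $P(\theta^{(l)})\ge p_0/2>e^{-4H^2}$. Since $\cos^2(\pi x)\le e^{-4\norm x_\T^2}$, this forces $\norm{\theta_i^{(l)}-\theta_i^*}_\T\le H^{-10}$ for every $i$.

By Lemma~\ref{lem:talbot}, $r_1x_1$ is within $H^{-3/2}$ of $\frac12+\Z$, and every other $r_ix_i$ is within $H^{-3/2}$ of $\Z$. As $2qH^{-3/2}<1/2$, the sum is nonzero.
\end{proof}

\subsection{An integral model}

We now realize these solutions with a quadratic form that has integer coefficients. Each one is laid along a long thin tube which avoids the nonzero integer points.

Let $p=4\Omega^3$, $\omega=(2^{-1},\dots,2^{-p})\in\R^p$, and
\[
Z=\{x\omega+y:|x|\le\Lambda^3,\ y\perp\omega,\ |y|\le\rho\}.
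\]
Since $2^{-p}=\Lambda^{-4}$, every $z\in Z$ satisfies
\begin{equation}\label{eq:forms}
|z_i-2z_{i+1}|\le3\rho\quad(1\le i<p),\qquad|z_p|\le3\rho .
\end{equation}
We use one copy of $\R^p$, called a \emph{block}, for each pair $(j,l)$ with $3\le j\le2q$ and $1\le l\le\Omega^6$. Their product is $\R^m$, where $\Omega^9\le m\le\Omega^{10}$. Define subsets of $\R^m$ by
\[
\Zc=\prod_{j,l}Z,\qquad\Zc_t=\prod_{j,l}\{x\omega+y\in Z:x\in Y_{H_j}(\vartheta_l+\Lambda h_lt)\}.
\]

\begin{prop}\label{prop:integral}
There are a positive definite integer matrix $G$ and a Schwartz function $\Phi$ on $\R^m$, with $\norm\Phi_2=1$ and $\hat\Phi$ supported in $B_{\Omega^{12}}$, such that $\int_{\Zc_t}|U_t^G\Phi|^2\ge\frac12$ for all $|t|\le\delta$.
\end{prop}

\begin{proof}
Work first in one block, with parameters $H,h,\vartheta$. Round the entries of $\Lambda h\,\omega\omega^T$ down to integers and add $(p+1)\mathrm{Id}$. The result $G_0$ satisfies
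\[
\mathrm{Id}\le G_0-\Lambda h\,\omega\omega^T\le(2p+1)\mathrm{Id}.
\]
With orthonormal coordinates $y_i$ on $\omega^\perp$, let
\[
\phi_\theta(x\omega+y)=c\,\Theta_H(x,\theta)\,\chi(x/\Lambda^3)\prod_{i=1}^{p-1}\chi(py_i/\rho),
\]
where $c$ is chosen so that $\norm{\phi_\vartheta}_2=1$. Then $\norm{\Delta\phi_\vartheta}_2\lesssim H^{15}+p^3\rho^{-2}\lesssim\Omega^{13}$. For $|t|\le\delta$ we approximate $U_t^{G_0}\phi_\vartheta$ in $L^2$ in three steps.

First, replacing $G_0$ by $\Lambda h\,\omega\omega^T$ costs $O(\delta p\,\Omega^{13})=O(\Omega^{-9})$. The new evolution is the multiplier $e(\Lambda ht\xi^2)$ in the single variable $x$.

Second, on $e(ax)\chi(x/\Lambda^3)$ this multiplier acts as the scalar $e(\Lambda hta^2)$, with relative error $O((1+|a|)\Lambda^{-2})$. Summing in $a$, we reach $\phi_{\vartheta+\Lambda ht}$ at a cost $O(H^{10}\Lambda^{-2})$.

Third, $\phi_\theta$ is supported in $Z$, and its norm on the set where $x\notin Y_H(\theta)$ is $O(e^{-H^4})$.

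All three errors are $O(\Omega^{-9})$. Let $G$ be the direct sum of the matrices $G_0$, and let $\Phi_0$ be the tensor product of the functions $\phi_\vartheta$. There are at most $\Omega^7$ blocks, so $\int_{\Zc_t}|U_t^G\Phi_0|^2\ge0.99$ and $\norm{\nabla\Phi_0}_2^2\lesssim\Omega^{20}$. A smooth frequency cutoff to $B_{\Omega^{12}}$ therefore changes $\Phi_0$ by $O(\Omega^{-2})$ in $L^2$. Normalize the result to get $\Phi$.
\end{proof}

From now on $m$ and $G$ are fixed, and $U_t=U_t^G$.

\section{Amplification in number fields}\label{sec:fields}

\subsection{Elementary facts on the lattices}

\begin{thm}[Martinet \cite{Mar}; see also {\cite[\S4]{CFKOZZ}}]
There is an absolute constant $D$ such that, for every sufficiently large power of two $d$, there is a totally real field of degree $d$ and discriminant at most $D^d$.
\end{thm}

Given $S$, choose such a field $K\subseteq\R$ with $\log S\le\Omega d\le2\log S$. Since $\Omega$ is much larger than $q$,
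\begin{equation}\label{eq:cheap}
\Omega^{26qd}\le S^{1/q}.
\end{equation}
Let $\sigma_1=\mathrm{id},\sigma_2,\dots,\sigma_d$ be the embeddings of $K$, and let $\sigma=(\sigma_\nu)_\nu\colon K^m\to(\R^m)^d$. Let $\Oc$ be the ring of integers and $\Oc^*$ its dual under the trace form, the inverse different. Then $\sigma(\Oc^m)$ and $\sigma((\Oc^*)^m)$ are dual lattices. Put
\[
\T_K=(\R^m)^d/\sigma((\Oc^*)^m),\qquad\iota(x)=(x,0,\dots,0)\quad(x\in\R^m),
\]
and give $\T_K$ its Haar probability measure. Its characters are $z\mapsto e(\sigma(a)\cdot z)$, $a\in\Oc^m$.

Every nonzero $\alpha\in\Oc^*$ satisfies $\prod_\nu|\sigma_\nu\alpha|\ge D^{-d}$. In particular,
\begin{equation}\label{eq:sep}
0\ne\alpha\in\Oc^*,\quad|\sigma_\nu\alpha|\le6/\Omega\ \text{ for all }\nu\ge2\quad\Longrightarrow\quad|\alpha|\ge2^{d+2}.
\end{equation}
Define a set of times and a set of approximate periods:
\begin{align*}
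\Tc&=\{\tau\in\Oc^*:|\sigma_\nu\tau|\le\delta\text{ for }\nu\ge2\},\qquad\Tc_Y=\Tc\cap[-Y,Y],\\
\Pc&=\{y\in(\Oc^*)^m:\sigma_\nu y\in\Omega\Zc\text{ for }\nu\ge2\}.
\end{align*}
Both are $2^d$-separated. For $\Tc$ this is \eqref{eq:sep}. For $\Pc$, apply \eqref{eq:sep} to the values of the independent integer forms in \eqref{eq:forms} at a difference of two elements.

A closed symmetric convex body in $\R^d$ contains at least $2^{-d}\mathrm{Vol}/\mathrm{Covol}$ points of any lattice \cite{vdC}. The lattice $\sigma(\Oc^*)$ has covolume at most $1$, so
\begin{equation}\label{eq:times}
\#\Tc_Y\ge\delta^dY\qquad(Y>0).
\end{equation}

\subsection{A quasiperiodic solution}

Given an additive map $\lambda\colon K\to(\R^m)^d$, a time $\tau\in\Tc$ and a set $\Kc\subseteq\R^m$, let $\Bc_\tau(\Kc)$ be the image in $\T_K$ of
\[
\Big(\Kc\times\prod_{\nu\ge2}\Zc_{-\sigma_\nu\tau}\Big)-\lambda(\tau).
\]

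\begin{prop}\label{prop:mass}
There are an additive map $\lambda$, a finite set $\Ac\subseteq\Oc^m$, and coefficients with $\sum_{a\in\Ac}|c_a|^2=1$, such that:
\begin{enumerate}[label=(\roman*)]
\item All $a\in\Ac$ have the same length $a_0\le2$, and $|\sigma_\nu a|\le2\Omega^{12}$ for all $\nu$.
\item If $F_\tau(z)=\sum_{a\in\Ac}c_a\,e(\sigma(a)\cdot z+\tau G(a))$ and $\mu_\tau=\int_{\Bc_\tau(B_1)}|F_\tau|^2$, then
$\sum_{\tau\in\Tc_S}\mu_\tau\gtrsim\Omega^{-51d}S$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a Schwartz function $\phi_*$ on $\R^m$ of norm $1$, with Fourier support in $B_1$. For $\tau\in\Tc$ let
\[
\Psi_\tau=\phi_*\otimes\bigotimes_{\nu\ge2}U_{-\sigma_\nu\tau}\Phi,\qquad
V_{\beta,\tau}(z)=\sum_{a\in\Oc^m}\hat\Psi_\tau(\sigma(a)+\beta)\,e(\sigma(a)\cdot z).
\]
Let $\beta$ run over a fundamental domain for $\sigma(\Oc^m)$. By Poisson summation and Parseval's identity in $\beta$, for any Borel set $\Bc\subseteq\T_K$ the integral $\int\!\int_\Bc|V_{\beta,\tau}|^2\,dz\,d\beta$ equals the integral of $|\Psi_\tau|^2$ over the preimage of $\Bc$. Let $\Bc^0_\tau$ denote $\Bc_\tau(B_1)$ formed with $\lambda=0$. Proposition~\ref{prop:integral} and \eqref{eq:times} give
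\[
\int\sum_{\tau\in\Tc_S}\int_{\Bc^0_\tau}|V_{\beta,\tau}|^2\,dz\,d\beta\gtrsim2^{-d}\delta^dS,\qquad\int\norm{V_{\beta,0}}_2^2\,d\beta=1 .
\]
Fix $\beta$ with $V_{\beta,0}\ne0$ for which the ratio of the two integrands is $\gtrsim2^{-d}\delta^dS$. Translating $\beta$ by $\sigma(\Oc^m)$ does not change $|V_{\beta,\tau}|$, so we may assume $\hat\Psi_0(\beta)\ne0$. Put $c_a=\hat\Psi_0(\sigma(a)+\beta)$. If $c_a\ne0$, then $|a|\le2$ and $|\sigma_\nu a|\le2\Omega^{12}$.

Since $G$ has integer entries, $\tau G(a)\in\Oc^*$ has integer trace. Hence, modulo $1$,
\[
-\sum_{\nu\ge2}\sigma_\nu(\tau)\,G(\sigma_\nu a+\beta_\nu)\equiv\tau G(a)-\sigma(a)\cdot\lambda(\tau)-\sum_{\nu\ge2}\sigma_\nu(\tau)G(\beta_\nu),
\]
where $\lambda(\tau)=(0,2\sigma_2(\tau)G\beta_2,\dots,2\sigma_d(\tau)G\beta_d)$. The last sum does not depend on $a$, so $|V_{\beta,\tau}(z)|=|F_\tau(z-\lambda(\tau))|$. Thus $\sum_\tau\mu_\tau\gtrsim2^{-d}\delta^dS\sum|c_a|^2$.

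Finally, sort the frequencies by the value of $a\cdot a\in\Oc$. All its conjugates lie in $[0,4\Omega^{24}]$, and $\sigma(\Oc)$ is $1$-separated in the sup norm. So there are at most $\Omega^{25d}$ classes. By Cauchy--Schwarz, one class satisfies the same inequality with an extra factor $\Omega^{-25d}$. Keep that class and normalize.
\end{proof}

\subsection{Lines meet few time slices}

\begin{prop}\label{prop:evade}
Let $\Kc\subseteq\R^m$ be symmetric and convex, with $\Omega\Kc\cap\Pc=\{0\}$. Then for every $z\in\T_K$ and $v\in\R^m$, the set
\[
\Tc'=\{\tau\in\Tc_S:z+\iota(\tau v)\in\Bc_\tau(\Kc)\}
\]
has fewer than $4S^{1/q}$ elements.
\end{prop}

\begin{proof}
Suppose not.

\emph{Step 1: there is an admissible relation.} By \eqref{eq:sep}, the distinct values of the sums $\sum_{i=0}^{q-1}2^i\tau_i$, $\tau_i\in\Tc'$, are $1$-separated. So there are at most $2^{q+1}S+1<(\#\Tc')^q$ of them, and two different tuples have the same sum. Subtract these, divide by $2^{i_0}$ where $i_0$ is the first index at which they differ, and collect equal times. This gives a balanced relation among distinct elements of $\Tc'$ with exactly two odd coefficients, and with all coefficients at most $2^q$ in size. Delete the zero coefficients and divide by the greatest common divisor, which is odd. At least three terms remain, since the times are distinct. So the relation is admissible.

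Among all admissible relations $\sum_{i=1}^jr_i\tau_i=0$ between distinct elements of $\Tc'$, choose one with $j$ minimal. Put $H=H_j$, and assume $r_1,r_2$ are odd.

\emph{Step 2: there is no other small relation.} We claim that $\sum c_i\tau_i\ne0$ for every balanced $c\in\Z^j\setminus\Z r$ with $|c|_\infty\le H^{22}$. Suppose the sum vanishes. Let $c'$ be the nonzero vector $r_1c-c_1r$ divided by the greatest common divisor of its entries. Then $c'_1=0$ and $|c'|_\infty\le2H^{23}$. Being primitive and balanced, $c'$ has at least two odd entries, so $c'_i$ is odd for some $i\ge3$. The balanced relation
\[
r'=c_i'r-r_ic'
\]
is congruent to $r$ modulo $2$, has $r_i'=0$, and has $|r'|_\infty\le4H^{24}\le H^{25}$. Reducing it as in Step 1 gives a shorter admissible relation. This contradiction proves the claim.

\emph{Step 3: one embedding separates all these sums from zero.} Let $\alpha=\sum c_i\tau_i$ with $c$ as in Step 2. Then $|\alpha|\le\Omega S$, and $|\sigma_\nu\alpha|\le1/D$ for $\nu\ge2$. If $|\sigma_\nu\alpha|<\Omega/\Lambda$ for $d'$ indices $\nu\ge2$, then
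\[
1\le\prod_\nu D|\sigma_\nu\alpha|\le D\Omega S\,(D\Omega/\Lambda)^{d'}.
\]
Since $S\le e^{\Omega d}$ and $\Lambda=2^{\Omega^3}$, we get $d'\le4d/\Omega^2$. There are at most $\Omega$ vectors $c$, so some $\nu\ge2$ satisfies $|\sigma_\nu\alpha|\ge\Omega/\Lambda$ for all of them. Therefore Proposition~\ref{prop:parity} applies to $s_i=-\Lambda\sigma_\nu\tau_i$. Let $l$ be the index it provides.

\emph{Step 4: the contradiction.} The point $z+\iota(\tau_iv)+\lambda(\tau_i)\in\T_K$ has a representative $z_i\in\Kc\times\prod_{\nu'\ge2}\Zc_{-\sigma_{\nu'}\tau_i}$. As $r$ is a balanced relation and $\lambda$ is additive, $\sum r_iz_i=\sigma(y)$ for some $y\in(\Oc^*)^m$. Since $\sum|r_i|\le\Omega$, we have $y\in\Omega\Kc\cap\Pc$, so $y=0$.

Let $x_i$ be the coefficient of $\omega$ in block $(j,l)$ of the $\nu$-th component of $z_i$. Then $x_i\in Y_H(\vartheta_l+h_ls_i)$ and $\sum r_ix_i=0$. This contradicts the choice of $l$.
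\end{proof}

\section{Power loss on short time intervals}\label{sec:envelopes}

We now prove Proposition~\ref{prop:window}. Each plane wave of Proposition~\ref{prop:mass} is multiplied by a random envelope which moves with it. At many times, all the envelopes lie on a common system of thin spherical shells. There they blur the quasiperiodic solution in only $q-3$ directions, which Proposition~\ref{prop:evade} can tolerate.

\subsection{Construction of the function}

Let $N=S^{1/q}$ and $P_j=SN^{-j/2}$. In this section $j$ runs over $0\le j\le q-4$, so $S^{1/2}N^2\le P_j\le S$. Let
\[
L=-(2G)^{-1},\qquad Q=[-\rho,\rho]^{m(d-1)},\qquad Q'=(1-\tfrac1m)Q .
\]
By \eqref{eq:sep}, $B_3\times Q$ injects into $\T_K$, and we regard it as a subset. For $W\subseteq B_3$, the Haar measure of $W\times Q$ is $\mathsf v|W|$ for a constant $\mathsf v>0$.

For $a\in\Ac$ and $\kappa=(\kappa',\kappa'')\in[1,3]\times[-5,5]$, define
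\[
g_{a,\kappa}(y)=N\,\chi\big(N(|y|^2-\kappa')\big)\,\chi\big(N(y\cdot a-\kappa'')\big).
\]
This is supported in $B_2$. Let $\Gamma_{a,\kappa}=g_{a,\kappa}\otimes\ind_Q$, a function on $\T_K$. Choose
\[
z,\zeta_j\in\T_K,\qquad t_j\in[-2S,2S],\qquad\kappa_j\in[1,3]\times[-5,5]
\]
independently and uniformly. Fix $\phi\in C_c^\infty(\R^m)$ equal to $1$ on $B_3$, and let $\Pi$ be the Fourier projection onto $B_1$. Set
\begin{align*}
\varphi_a(x)&=\phi(Lx/S)\prod_j\Gamma_{a,\kappa_j}\Big(\zeta_j+\iota\Big(\frac{Lx+t_ja}{P_j}\Big)\Big),\\
f(x)&=\sum_{a\in\Ac}c_a\,e(\sigma(a)\cdot z+a\cdot x)\,\Pi\varphi_a(x),\\
u_0(x,t)&=\sum_{a\in\Ac}c_a\,e(\sigma(a)\cdot z+a\cdot x+tG(a))\,\varphi_a(x+2tGa).
\end{align*}
The functions $\varphi_a$ are smooth, since $\iota$ moves only the first component. Also $\hat f$ is supported in $B_3$. Put $\Mc=S^m\mathsf v^{q-3}$.

\begin{lemma}\label{lem:approx}
We have $\E\norm f_2^2\lesssim\Mc$, and $\E\norm{U_tf-u_0(\cdot,t)}_2^2\lesssim N^{-2}\Mc$ for $|t|\le S$.
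\end{lemma}

\begin{proof}
Averaging in $\kappa$ gives $\E|g_{a,\kappa}|^2\lesssim\ind_{B_2}$ and $\E|\nabla g_{a,\kappa}|^2\lesssim N^2\ind_{B_2}$. Averaging also in the $\zeta_j$,
\[
\E\norm{\varphi_a}_2^2\lesssim\Mc,\qquad\E\norm{\nabla\varphi_a}_2^2\lesssim(N/P_{q-4})^2\Mc=S^{-1}N^{-2}\Mc .
\]
For any $\varphi$ we have
\[
U_t[e(a\cdot x)\varphi](x)=e(a\cdot x+tG(a))\,(U_t\varphi)(x+2tGa).
\]
By Plancherel, $\norm{U_t\Pi\varphi-\varphi}_2\lesssim S^{1/2}\norm{\nabla\varphi}_2$ for $|t|\le S$. Terms with different $a$ are orthogonal in $z$, and both claims follow.
\end{proof}

\subsection{Construction of the weight}

For $\mathbf y=(y_j)_j$ with $y_j\in\R^m$, and for $C>0$, let
\[
\Kc(\mathbf y,C)=\Big\{\sum_j\eta_jy_j:|\eta_j|\le N^2\Big\}+B_C .
\]
Put $C_1=3+2q\norm L$. For $\tau\in\Tc_S$, let $E_\tau$ be the set of $x$ with $|Lx|\le S$ such that:
\begin{enumerate}[label=(\alph*)]
\item for each $j$, $(\tau-t_j)/P_j=\tau_j+s_j$ with $\tau_j\in\Tc$ and $|s_j|\le\frac1{100}$;
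\item for each $j$, $\zeta_j+\iota(Lx/P_j)\in\{y_j\}\times Q'$ for some $y_j$ with $\frac32\le|y_j|^2\le\frac52$;
\item $\Omega\Kc(\mathbf y,C_1)\cap\Pc=\{0\}$;
\item for each $j$, $\big||y_j|^2-\kappa_j'-2s_j\kappa_j''-s_j^2a_0^2\big|\le2/N$;
\item $z+\iota(x)\in\Bc_\tau(\Kc(\mathbf y,1))$.
\end{enumerate}
When they exist, $\tau_j,s_j,y_j$ are unique. Finally let
\[
E=\bigcup_{\tau\in\Tc_S}E_\tau\times[\tau,\tau+1].
\]

\subsection{The mass on the weight}

\begin{lemma}\label{lem:lower}
We have $\E\sum_{\tau\in\Tc_S}\int_{E_\tau}|u_0(x,\tau)|^2\,dx\gtrsim N^{-1}S\Mc$.
\end{lemma}

\begin{proof}
Fix $\tau\in\Tc_S$ and $x$ with $|Lx|\le S$. Conditions (a)--(c) depend only on the $t_j$ and $\zeta_j$, and we first bound their probability.

For each $j$, (a) has probability $\gtrsim\delta^d$, by \eqref{eq:times} with $Y=S/(2P_j)$. Independently, (b) has probability $\gtrsim3^{-d}\mathsf v$. Given (a) and (b), the $y_j$ are independent and rotation invariant, so they span a uniformly random subspace of dimension $q-3$. If (c) fails, this subspace passes within $O(1)$ of some nonzero $y\in\Pc$ with $|y|\lesssim N^2$. For a given $y$ this has probability $O(|y|^{q-m})$. As $\Pc$ is $2^d$-separated, a dyadic sum bounds the total by
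\[
O(2^{-dm}N^{2q})=O(2^{-dm}S^2)=O(S^{-1}).
\]
Hence (a)--(c) hold with probability $\gtrsim(\Omega^{-26d}\mathsf v)^{q-3}$.

Now fix $t_j,\zeta_j$ for which (a)--(c) hold. Note that $L(x+2\tau Ga)=Lx-\tau a$. Since $\tau_ja\in(\Oc^*)^m$, in $\T_K$ we have
\[
-\iota(\tau_ja)=\big(0,\sigma_2(\tau_ja),\dots,\sigma_d(\tau_ja)\big).
\]
The entries on the right have size at most $2\delta\Omega^{12}\le\rho/m$, so this translation carries $Q'$ into $Q$. Therefore
\[
\varphi_a(x+2\tau Ga)=\prod_jg_{a,\kappa_j}(y_j-s_ja)\qquad(a\in\Ac).
\]
Because $|y|^2=|y-sa|^2+2s(y-sa)\cdot a+s^2a_0^2$, condition (d) holds whenever $u_0(x,\tau)\ne0$.

Since $|a|=a_0$ on $\Ac$, the $j$-th factor equals $G_j(y_j\cdot a)$, where
\[
G_j(\xi)=N\,\chi\big(N(|y_j|^2-2s_j\xi+s_j^2a_0^2-\kappa_j')\big)\,\chi\big(N(\xi-s_ja_0^2-\kappa_j'')\big).
\]
Let $M_\kappa$ be the Fourier multiplier on $L^2(\T_K)$ with symbol $\prod_jG_j(y_j\cdot a)$, $a\in\Oc^m$. Then $u_0(x,\tau)=M_\kappa F_\tau(z+\iota(x))$. We use two properties of this operator.

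First, the symbol of $\E_\kappa M_\kappa^*M_\kappa$ is at most $\gamma=20^{-(q-3)}$ everywhere. It equals $\gamma$ on $\Ac$, because there $1.4\le|y_j-s_ja|^2\le2.6$ and $|(y_j-s_ja)\cdot a|\le4$.

Second, $M_\kappa$ is the integral of the translations by $\iota(\sum\eta_jy_j)$ against $\prod_j\hat G_j(\eta_j)\,d\eta_j$. Here $|\hat G_j(\eta)|\lesssim_A(1+|\eta|/N)^{-A}$ for every $A$. So with $\Bc=\Bc_\tau(B_1)$ and $\Bc'=\Bc_\tau(\Kc(\mathbf y,1))$, the operator $(1-\ind_{\Bc'})M_\kappa\ind_\Bc$ has norm $O(S^{-10})$.

Together these give
\[
\gamma\mu_\tau=\E_\kappa\langle M_\kappa F_\tau,\,M_\kappa\ind_\Bc F_\tau\rangle\le\tfrac12\E_\kappa\norm{\ind_{\Bc'}M_\kappa F_\tau}_2^2+\tfrac12\gamma\mu_\tau+O(S^{-10}).
\]
Consequently
\[
\E_{\kappa,z}\big[\ind_{E_\tau}(x)|u_0(x,\tau)|^2\big]=\E_\kappa\norm{\ind_{\Bc'}M_\kappa F_\tau}_2^2\ge\gamma\mu_\tau-O(S^{-10}).
\]
Multiply by the probability of (a)--(c), integrate in $x$, and sum in $\tau$ using Proposition~\ref{prop:mass}(ii). The result is $\gtrsim\Omega^{-26qd}S\Mc$, and \eqref{eq:cheap} finishes the proof.
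\end{proof}

\subsection{The weight along lines}

\begin{lemma}\label{lem:lines}
For every value of the random parameters, $E$ satisfies (ii) and (iii) of Proposition~\ref{prop:window}.
\end{lemma}

\begin{proof}
(ii) Only times $\tau$ within distance $1$ of $I$ matter. Among those satisfying (a), the number $s_j$ varies by $O(S^{1/2}/P_j)=O(N^{-2})$, since $\Tc$ is $1$-separated. By \eqref{eq:sep}, the set
\[
\mathcal C_j=\{y\in\R^m:\zeta_j+\iota(y)\in\{0\}\times Q\}
\]
is $2^d$-separated. By (b), $Lx/P_j-y_j\in\mathcal C_j$. So by (d), for all these $\tau$ and all $x\in E_\tau$, the point $Lx/P_j$ lies within $O(1/N)$ of a sphere centered in $\mathcal C_j$. Its radius is $\asymp1$ and can be chosen independently of $x$ and $\tau$.

A line meets such a shell in at most two segments, each of length $O(N^{-1/2})$. Hence any segment of length $P_j$ meets $\bigcup_\tau E_\tau$ in a set covered by $O(1)$ segments of length $P_jN^{-1/2}=P_{j+1}$. Start from $P_0=S$ and iterate. Every line in $\R^m$ then meets $\bigcup_\tau E_\tau$ in a set covered by $O(1)$ segments of length $S^{1/2}N^2$. This gives (ii).

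(iii) Write $\ell=\{(x(t),t)\}$ with $x(t)=x_0+tv$. Cover $[0,1]$ by $O(1+V)$ intervals $J$ of length $1/(1+V)$. Fix one such $J$, a point $s\in J$, and one of the $O(S^{2/q})$ balls from (ii). It suffices to show that only $O(S^{1/q})$ times $\tau$ have $x(\tau+s')$ in both $E_\tau$ and this ball for some $s'\in J$.

Let $\mathbf y$ be the tuple in (b) for one such point, and let $\mathbf y'$ be the tuple for any other. Since $B_3\times Q$ injects into $\T_K$,
\[
|y_j-y'_j|\le2\norm LS^{1/2}/P_j\le2\norm LN^{-2}.
\]
Also $|x(\tau+s')-x(\tau+s)|\le1$. So (e) implies, for each of these $\tau$,
\[
z+\iota(x(s))+\iota(\tau v)\in\Bc_\tau(\Kc(\mathbf y,C_1)).
\]
By (c), Proposition~\ref{prop:evade} applies to $\Kc(\mathbf y,C_1)$ and gives the required bound.
\end{proof}

\subsection{Proof of Proposition \ref{prop:window}}

\begin{proof}
Since $\#\Tc_S\lesssim S$, the errors in Lemma~\ref{lem:approx} total $O(N^{-2}S\Mc)$. This is negligible beside the bound of Lemma~\ref{lem:lower}. As $\E\norm f_2^2\lesssim\Mc$, some choice of the random parameters gives $f\ne0$ and
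\[
\sum_{\tau\in\Tc_S}\int_{E_\tau}|U_\tau f|^2\,dx\gtrsim S^{1-1/q}\norm f_2^2 .
\]
For any $C^1$ function, $|h(0)|^2\le2\int_0^1(|h|^2+|h'|^2)$. So the left side is at most
\[
2\int_E\big(|U_tf|^2+|U_tf_1|^2\big),\qquad\text{where }\hat f_1(\xi)=2\pi iG(\xi)\hat f(\xi).
\]
Since $\norm{f_1}_2\lesssim\norm f_2$, one of $f$ and $f_1$ satisfies (i) after normalization. Lemma~\ref{lem:lines} gives (ii) and (iii), and $m\le\Omega^{10}\le\exp\exp(O(q))$.
\end{proof}

This completes the proofs of Theorems \ref{thm:main}, \ref{thm:normal} and \ref{thm:model}.

\end{document}
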